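\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\var}{Var}

\begin{document}
\title{On the order of the localization length for the Anderson model on a bar}
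\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model on a bar whose cross-section is a torus of dimension at least two with
$W$ sites. For Cauchy potentials of fixed small strength, and energies in an interval inside the free
band, we show that the lowest non-negative Lyapunov exponent is at most $C/W$. It is also at least
$c/W$. So the localization length is proportional to the cross-section, as predicted by Thouless.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $d\ge3$. For $L\ge3$ let $\mathbb T=(\Z/L\Z)^{d-1}$ and $W=L^{d-1}$. Our subject is the random
operator
\[
(H\psi)(x)=-\sum_{y\sim x}\psi(y)+V_x\psi(x)
\]
on the bar $\Z\times\mathbb T$, where the $V_x$ are independent and have the Cauchy density
$\lambda/(\pi(v^2+\lambda^2))$. This is an instance of the strip model of width $W$ of Binder,
Goldstein, and Voda \cite{BGV15}, with the hopping on $\mathbb T$ as the vertical operator. The
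localization length at energy $E$ is $1/\gamma_W^E$, where $\gamma_W^E$ is the lowest non-negative
Lyapunov exponent.

Thouless \cite{Tho77} predicted that a metallic wire localizes at the length at which its resistance
is of order one. That length is proportional to $W$, and the expectation $\gamma_W^E\asymp1/W$ is
recorded in \cite{BGV14}. For diagonal disorder, the localization length was bounded from above by
$\exp(CW(\log W)^4)$ in \cite{Bou13} and by $\exp(CW^2)$ in \cite{BGV15}. Schulz-Baldes \cite{SB04}
studied the limit of small disorder at fixed width. The correct power of the width is known for band
matrices and block models, where every layer carries a full random matrix
\cite{YY25,Dro25,Dro26,Yin26}. For diagonal disorder of fixed strength we know of no earlier lower
bound on the localization length that grows with $W$. Such a bound is a statement about
delocalization. We will prove one of the optimal order.

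A \emph{segment} is a set $\Lambda=[a,b]\times\mathbb T$. We write $H_\Lambda$ for the Dirichlet
restriction, $G_\Lambda^E=(H_\Lambda-E)^{-1}$, and $x_1$ for the longitudinal coordinate of $x$. Let
$\Sigma_n^E$ be the sum of $|G^E_\Lambda(x,y)|^2$ over $x_1=1$, $y_1=n$, for
$\Lambda=[1,n]\times\mathbb T$. The theory of transfer matrices \cite{BL85,GM89} gives
\begin{equation}\label{eq:gamma}
\gamma_W^E=-\lim_{n\to\infty}\frac1{2n}\E\log\Sigma_n^E .
\end{equation}
The main estimate is a lower bound for the Green's function. Its proof is completed in section
\ref{sec:bar}.

\begin{theorem}\label{thm:green}
Let $I\subset(-2d,-2d+2)$ be compact. There is $\lambda_0=\lambda_0(d,I)>0$ such that for
$0<\lambda\le\lambda_0$, $E\in I$, $L\ge3$, every segment $\Lambda$, and all $x,y\in\Lambda$,
\[
\E\log|G_\Lambda^E(x,y)|\ge-C_0\frac{|x_1-y_1|}{W}-C_0L^{11d},\qquad C_0=C_0(d,I,\lambda).
\]
\end{theorem}

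By \eqref{eq:gamma} this gives $\gamma_W^E\le C_0/W$. For Cauchy potentials the opposite inequality is
much easier, and we include it as Proposition \ref{prop:easy}. Together they yield the Thouless law.

\begin{theorem}\label{thm:main}
For $I$ and $\lambda$ as in Theorem \ref{thm:green} there are $c_0,C_0>0$ such that
\[
\frac{c_0}{W}\le\gamma_W^E\le\frac{C_0}{W}\qquad\text{for all }E\in I,\ L\ge3 .
\]
\end{theorem}

\begin{remark}
The disorder is fixed while $L\to\infty$, and there is no logarithmic loss. For $d=3$ the localization
length is of order $L^2$, so its ratio to the side $L$ diverges. This is the finite-size scaling
criterion for a metal. We do not identify the limit of $W\gamma_W^E$, and the Cauchy law is used in an
essential way. For $d=2$ the upper bound on $\gamma^E_W$ is expected to be false, because of
localization in the plane (cf.\ \cite{OAI26b}).
\end{remark}

We now describe the proof. Averaging a bounded analytic function over a Cauchy variable replaces the
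variable by an absorbing potential \cite{Llo69}. A site whose potential has not been revealed therefore
acts as a voltage probe in the sense of B\"uttiker \cite{But86}. The transmission probabilities between
the probes form a resistor network. Revealing one potential changes this network, on average, by the
star--mesh transformation. As long as every probe spreads its current over many others the fluctuations
are small, and we control them by a matrix martingale of the kind used by Kyng and Sachdeva \cite{KS16}
for approximate Gaussian elimination. A multi-scale analysis shows that we can reveal all but a very
sparse set of potentials and still have a network that dominates a fixed multiple of the lattice.

On the bar we then take a window of length $W$, whose resistance is of order one, and go on revealing
until a \emph{bounded} number of probes is left in it. If we have to stop early, with $n$ probes left,
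two marked probes are still joined by a chain of amplitudes of size at least $c/n$. By subharmonicity,
whatever happens afterwards costs only $O(n\log n)$ in $\E\log|G|$. Stopping early is so unlikely that
the expected cost is bounded. A triangle inequality for $\E\log|G|$ finishes the proof.

The closest work to our multi-scale analysis is the preprint \cite{OAI26a} on absolutely continuous
spectrum for uniform potentials on $\Z^d$. It also transports the network given by the Ward identity
through an adaptive revelation and controls fourth moments of rows. It also removes defects by a drift
argument for regularized projection weights, as we do in Lemma \ref{lem:heal}. That construction ends
with positive damping on at least half of the sites of a cube and does not treat bars. We use none of
its results.

\section{Unrevealed potentials as a resistor network}\label{sec:net}

We write $|x|$ for the sup norm and $\Lambda_r(x)=\{y:|y-x|\le r\}$. Constants $c,C$ depend on $d$ and
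$I$ only, unless we say otherwise.

Attach to every site an independent planar Brownian motion started at $-i\lambda$, and realize $V_x$ as
the point where it first hits $\R$. A \emph{state} on a finite set $\Lambda$ is obtained by running these
motions one at a time, with all decisions based on the paths seen so far. Let $z_x$ be the current
position at $x$, and $\eta_x=-\Im z_x$. Let $\cH$ be $H_\Lambda-E$ with $V$ replaced by $z$, and
$G=\cH^{-1}$. Sites with $\eta_x>0$ are called \emph{probes}. To \emph{close} a probe is to run its
motion to the end. A null vector of $\cH$ vanishes at the probes, so it is a null vector of
$H_\Lambda-E$. Hence almost surely $G$ exists at all times. It is symmetric, and
\begin{equation}\label{eq:ward}
\Im\ip{f,Gf}=\sum_x\eta_x|(Gf)(x)|^2 .
\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item For fixed $X\subset\Lambda$, the probability that $\norm{1_XG1_X}\ge t$ at some time is at most
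$C|X|^2(\lambda t)^{-1/2}$.
\item Conditionally on a state, $\E\log|G_\Lambda^E(x,y)|\ge\log|G(x,y)|$.
\item Conditionally on a state in which $y$ is a probe,
\[
\E\log|G_\Lambda^E(x,x')|\ge\E\log|G_\Lambda^E(x,y)|+\E\log|G_\Lambda^E(y,x')|+\log\eta_y .
\]
\item For a segment $\Lambda$ we have
$(\E\log^2|G_\Lambda^E(x,y)|)^{1/2}\le C(\lambda,E)\,W(W+|x_1-y_1|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) At energy $E+i\eta$ the sum $\sum_{x,y\in X}|G(x,y)|^{1/2}$ is a bounded submartingale. Its final
expectation is at most $C|X|^2\lambda^{-1/2}$, by \cite{AM93}. Apply Doob's inequality and let
$\eta\to0$.

(ii) As a function of one potential $v$, an entry of $G$ has the form $(\alpha+\beta v)/(v-\sigma)$ with
$\Im\sigma\ge0$. The logarithm of its modulus is subharmonic in the lower half-plane. Close the probes
one by one.

(iii) Condition also on all potentials except $V_y$. By the rank one formula, the ratio of
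$G^E_\Lambda(x,x')$ to $G^E_\Lambda(x,y)G^E_\Lambda(y,x')$ is $(V_y-\sigma)(1+\beta(V_y-\sigma))$ with
real $\sigma,\beta$. Its mean log-modulus is $\log|u(1+\beta u)|$, where $u=z_y-\sigma$. Finally,
$|1+\beta u|\ge\eta_y/|u|$.

(iv) We follow \cite[section 3]{BGV15}. Let $F$ consist of the layers from $x$ to $y$, with one more on
each side where there is one. Take the Schur complement onto $F$, and write $G^E_\Lambda(x,y)=p/q$ by
Cramer's rule. The polynomials $p,q$ are affine in each $V_u$, $u\in F$. Each has a coefficient $\pm1$:
for $p$, take the product of the $V_u$ off a shortest path from $x$ to $y$. The event
$|\alpha+\beta V|\le s\max(|\alpha|,|\beta|)$ has probability at most $C(\lambda)s$. By induction on
the variables, $\log^-|p|$ and $\log^-|q|$ have $L^2$ norms $O(|F|)$. Hadamard's inequality and (i)
bound the positive parts.
\end{proof}

By \eqref{eq:ward} the matrix $S=1+2i\sqrt\eta\,G\sqrt\eta$, indexed by the probes, is symmetric and
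unitary. Put $T_{ab}=|S_{ab}|^2$ and, for real $\varphi$,
\[
\cE(\varphi)=\tfrac12\sum_{a,b}T_{ab}(\varphi_a-\varphi_b)^2=\ip{\varphi,(1-T)\varphi}
=\tfrac12\norm{[S,\varphi]}_{HS}^2 .
\]

\begin{lemma}\label{lem:super}
For deterministic $\varphi:\Lambda\to\R$ and any state,
$\E\,\cE(\varphi)\le2\lambda^{-2}\norm{[H_\Lambda,\varphi]}_{HS}^2$.
\end{lemma}
\begin{proof}
The bound holds initially, when $\norm G\le1/\lambda$. Since $\cE(\varphi)$ is bounded, it suffices to
see that it is superharmonic in each $z_x$. We may assume $\varphi_x=0$. By the symmetry of $G$,
$\partial_{z_x}\bar\partial_{z_x}\cE(\varphi)=-4\big(\sum_a\varphi_a\eta_a|G(a,x)|^2\big)^2$.
\end{proof}

Let us close a single probe $x$. The number $\zeta_x=(V_x-z_x)/(V_x-\bar z_x)$ is uniform on the unit
circle. Put $w=(\bar\zeta_x-S_{xx})^{-1}$ and $d_x=1-T_{xx}$. The rank one formula gives
\begin{equation}\label{eq:step}
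G'=G+2i\eta_xw\,G\delta_x\delta_x^TG,\qquad S'_{ab}=S_{ab}+wS_{ax}S_{xb}.
\end{equation}
If $d_x>0$ then $\E w=0$, $\E|w|^2=1/d_x$, and $|w|\le2/d_x$. So $\E T'_{ab}=T_{ab}+T_{ax}T_{xb}/d_x$.
This says that $\E\,\cE'$ is the minimum of $\cE$ over $\varphi_x$. We call such a partial minimum of a
form its \emph{reduction}. Put
\[
\cM_x=\cE'-\E\,\cE',\qquad\var_x(\varphi)=\min_{t\in\R}\sum_{a\ne x}T_{xa}(\varphi_a-t)^2 .
\]
With $u_a=\varphi_aS_{ax}$ for $a\ne x$ and $u_x=0$, we have
\[
\cM_x(\varphi)=-2\Re(w\,u^T\bar Su)-(|w|^2-1/d_x)\Big(\sum_{a\ne x}T_{xa}\varphi_a\Big)^2 .
\]
Adding a constant to $\varphi$ does not change $\cM_x$. Therefore
\begin{equation}\label{eq:M}
\pm\cM_x\le10\,d_x^{-1}\var_x,\qquad\sum_x\var_x\le2\cE .
\end{equation}
If we close a set $D$ and $X$ is the set of the other probes, then
\begin{equation}\label{eq:block}
S'=S_{XX}+S_{XD}\,\Theta(1-S_{DD}\Theta)^{-1}S_{DX},\qquad\Theta=\operatorname{diag}(\zeta_x)_{x\in D}.
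\end{equation}

\begin{proposition}\label{prop:easy}
For all $E\in\R$ and $0<\lambda\le1$ we have $\gamma_W^E\ge c(\lambda)/W$.
\end{proposition}
\begin{proof}
Here constants depend on $\lambda$. On $[1,n]\times\mathbb T$ close all sites except those of the two
end layers. Let $X_n$ be the Hilbert--Schmidt norm of the block of $G$ between these layers. Lemma
\ref{lem:super} with $\varphi=x_1$ gives $\E X_n^2\le CW/n$.

Join two independent such segments, of lengths $n$ and $n'$, and let $D$ be the two middle layers. We
have $\norm{G_{DD}}\le1/\lambda$. By the resolvent identity, the blocks of $S$ from the left end to $D$,
from $D$ to the right end, and from end to end have Hilbert--Schmidt norms at most $CX_n$, $CX_{n'}$,
and $CX_nX_{n'}$. Now close $D$. For a contraction $Y$, the function $\ip{f,(1-\zeta Y)^{-1}f}$ has
positive real part in the unit disk. Kolmogorov's inequality and polarization show that the mean of
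$|\ip{f,(1-\zeta Y)^{-1}f'}|^{1/2}$ over the circle is at most $C(\norm f\norm{f'})^{1/2}$. Testing on
independent Gaussian vectors, we get
\[
\E\norm{B_1\Theta(1-S_{DD}\Theta)^{-1}B_2}_{HS}^{1/2}\le C(\norm{B_1}_{HS}\norm{B_2}_{HS})^{1/2},
\]
because $\zeta\Theta$ has the law of $\Theta$ (cf.\ \cite{AENSS06}). By \eqref{eq:block}, the numbers
$a_n=\E X_n^{1/2}$ satisfy $a_{n+n'}\le Ca_na_{n'}$. So $a_{jn}\le e^{-j}$ for some $n\le CW$ and all
$j$. Closing an end layer multiplies the end-to-end block by $1-(V+i\lambda)G'$, restricted to that
layer, or by the transpose. By Lemma \ref{lem:basic}(i) this raises the expected logarithm by an amount
bounded in $n$. Now use \eqref{eq:gamma}.
\end{proof}

\section{Stability of the network under the closing of probes}\label{sec:close}

In this section we condition on a state. We single out a set $N$ of \emph{active} probes. Let $\cV$ be a
space of real functions on the probes, defined by linear conditions on the values off $N$. Let $\cP\ge0$
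be a quadratic form in the values off $N$, and suppose that $\cF=\cE+\cP$ is positive definite on $\cV$.
Inequalities between forms are meant on $\cV$. When active probes $x_1,x_2,\dots$ are closed, put
\[
\cL_t=\cF+\cM_{x_1}+\dots+\cM_{x_t}.
\]
Completing a square at each step shows that the current form $\cF_t=\cE_t+\cP$ is the reduction of
$\cL_t$ to the remaining probes. In particular $\cE_t\le\cL_t$.

For $a\in N$ let $\mu^a$ be the vector of the $T_{ab}$, where $b\ne a$ runs over the active probes. For
a set $Y$ of probes let $g_Y=(1-T_{YY})^{-1}$. For $X\subset N$ let $1-T^X$ be the reduction of
$1-T_{NN}$ to $X$. The matrix $T^X$ is symmetric and substochastic. Expanding in paths gives
\begin{equation}\label{eq:TX}
T^X_{ab}\le g_Y(a,b)\qquad\text{if }a\ne b\text{ and }Y\supset(N\setminus X)\cup\{a,b\}.
\end{equation}
Given $B\subset N$, we say that $N$ is \emph{$\alpha$-flat for $B$} if $\norm{\mu^a}_2\le\alpha$ for
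all $a\in N$ and the following holds whenever $N\setminus B\subset X\subset N$. The off-diagonal part of
$T^X$ is within $\alpha^{1/10}$, in operator norm, of a symmetric substochastic matrix with entries at
most $\alpha^3$. If $B=N$ we just say \emph{$\alpha$-flat}.

\begin{lemma}\label{lem:green}
Let $K\ge1$, and let $a\ne b$ be in $Y$. Below, $\varphi$ is any function supported in $Y$.
\begin{enumerate}[(i)]
\item Suppose that $T_{yy'}\le\eps\le1$ for distinct $y,y'\in Y$, and that
$\sum\mu_y\varphi_y^2\le K(\norm\mu_2^{1/3}+\eps^{1/6})\cE(\varphi)$ for all subprobability vectors
$\mu$. Then $g_Y(a,b)\le4K^2\eps^{1/12}$.
\item Suppose that $\norm\varphi_{12}^2\le K\cE(\varphi)$, and that $\sum_{y'}T_{yy'}|y-y'|\le r$ for
$y\in Y$. Then $g_Y(a,b)\le CK^2(r/|a-b|)^{1/11}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By duality, $\ip{\mu,g_Y\mu}\le K(\norm\mu_2^{1/3}+\eps^{1/6})$. In particular
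$1/d_y\le g_Y(y,y)\le2K$. Let $\mu=(T_{ay})_{y\in Y\setminus\{a\}}$, so that $\norm\mu_2^2\le\eps$. Apply
Cauchy--Schwarz to $g_Y(a,b)=\ip{\mu,g_Y\delta_b}/d_a$.

(ii) Let $p_t=e^{-t(1-T_{YY})}$. Nash's argument \cite{CKS87} gives $p_t(a,b)\le C(K/t)^{6/5}$. Markov's
inequality for the displacement of the walk gives $p_t(a,b)\le tr/|a-b|$. Integrate the smaller bound.
\end{proof}

We will often use that, for a subprobability vector $\mu$,
\begin{equation}\label{eq:holder}
\textstyle\sum\mu_y\varphi_y^2\le\norm\mu_{6/5}\norm\varphi_{12}^2\le\norm\mu_2^{1/3}\norm\varphi_{12}^2 .
\end{equation}

\begin{proposition}\label{prop:thin}
Let $\alpha$ be small, $\delta=\alpha^{1/8}$, $n=2+\dim\cV$, $K\ge1$, and
$\max(K,\log n)\le\alpha^{-1/1000}$. Suppose that $N$ is $\alpha$-flat for $B$ and that
$\max_N\varphi^2\le K\cF(\varphi)$. Close some or all of the probes of $B$, one at a time. Suppose that,
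when $B_t$ is the remaining part of $B$, each probe is chosen with conditional probability at most
$2/|B_t|$, and that the chosen probe $x$ satisfies
\begin{equation}\label{eq:jump}
\var_x\le K^2\alpha^{1/3}\cF .
\end{equation}
Stop as soon as one of the bounds
\begin{equation}\label{eq:keep}
(1-\delta)\cF\le\cL_t\le(1+\delta)\cF,\qquad\max_a\norm{\mu^a}_2\le3\alpha
\end{equation}
fails. Then the first bound always holds with $2\delta$ in place of $\delta$. With probability at least
$1-\exp(-\alpha^{-1/200})$ neither bound fails, and for every remaining active $a$
\begin{equation}\label{eq:new}
\Big(\sum_{b\ne a\text{ active}}|S^t_{ab}-S_{ab}|^4\Big)^{1/2}\le\alpha^{1.08}.
\end{equation}
\end{proposition}
\begin{proof}
Before stopping, $d_x=\cF_t(\delta_x)\ge1/(2K)$. Represent forms by matrices in an $\cF$-orthonormal
basis. By \eqref{eq:M} and \eqref{eq:jump} we have $\norm{\cM_x}\le20K^3\alpha^{1/3}\le\delta$ and
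$\cM_x^2\le CK^4\alpha^{1/3}\var_x$. Since $\sum_x\var_x\le2\cL_t\le4$, the predictable quadratic
variation of the martingale $\cL_t$ is at most $CK^4\alpha^{1/3}\log n$. By Lemma \ref{lem:mart}(i) the
first bound in \eqref{eq:keep} fails with probability at most $\exp(-\alpha^{-1/20})$.

Let $Q_{ab}=\sum_{s\le t}T_{ax_s}T_{x_sb}$, with each term evaluated just before its step. By
\eqref{eq:step} and Lemma \ref{lem:mart}(ii), outside an event of probability
$\exp(-c\alpha^{-1/100})$ we have, for all $a\ne b$ and $t$,
\[
|S^t_{ab}-S_{ab}|^2\le K^2\alpha^{-1/100}(Q_{ab}+\alpha^2/n).
\]
Fix $a$ and consider the vector $(Q_{ab})_b$. The conditional mean of its increment is entrywise at most
$2T^\circ\mu^a/|B_t|$, where $T^\circ$ is the off-diagonal part of the current $T$ on the current active
set $X$. By \eqref{eq:keep}, $T^\circ$ is within $4\delta$ of the off-diagonal part of $T^X$. So flatness
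gives
\[
\norm{T^\circ\mu^a}_2\le3\alpha(\alpha^{1/10}+4\delta)+\alpha^{3/2}\le C\alpha^{1.1}.
\]
The increments have norm at most $3\alpha T_{ax}\le9\alpha^2$, and their conditional second moments add
up to at most $C\alpha^4\log n$. By Lemma \ref{lem:mart}(i), the martingale part has norm at most
$\alpha^{3/2}$ for all $a$, except with probability $\exp(-\alpha^{-1/4})$. Hence
$\norm{(Q_{ab})_b}_2\le C\alpha^{1.1}\log n$. This proves \eqref{eq:new} up to and including the
stopping time. It follows that $\norm{\mu^a}_2\le2\alpha+2\alpha^{1.08}<3\alpha$.
\end{proof}

The next lemma closes a small set of probes about which nothing is known.

\begin{lemma}\label{lem:heal}
Let the probes be partitioned into $N$, $U$, $D$, and let $M\ge\max(|D|,K)$ be large. Suppose that every
$\varphi\in\cV$ vanishes on $D$ and satisfies
\[
\norm\varphi_{12}^2\le K\cF(\varphi),\qquad\max_U\varphi^2\le M^{-1000}\cF(\varphi).
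\]
Suppose that $T_{ab}\le M^{-3000}$ for distinct $a,b\in N$, and that $|S_{ab}|\le\exp(-M^{500})$ whenever
$|a-b|>r$. Then, with probability at least $1-e^{-M/2}$, we can close $D$ and some active probes within
distance $M^{404}r$ of $D$, so that the following holds. The new form is at least $1-M^{-9}$ times the
reduction of $\cF$, and $T_{ab}\le M^{-199}$ for distinct active $a,b$.
\end{lemma}
\begin{proof}
Put $\tau=e^{-M}$ and $\theta=M^{-200}$. Let $X$ be the current set of probes off $D$, and
\[
\Gamma=S_{XD}^*S_{XD}+\tau=1+\tau-S_{DD}^*S_{DD},\qquad\pi_a=S_{aD}\Gamma^{-1}S_{aD}^* .
\]
Then $\pi_a\le1$ and $\sum_X\pi_a\le M$. As long as some active $x$ has $\pi_x\ge\theta$, close it.

Such a step adds $wss^T$ to $S_{DD}$, where $s=S_{Dx}$. Let $u=\Gamma^{-1/2}\bar s$ and
$v=\Gamma^{-1/2}S_{DD}^*s$. Then $\norm u^2=\pi_x$. Since $S_{DD}$ is symmetric,
$\norm v^2+\norm s^2=(1+\tau)\pi_x$. Evaluating a rank two determinant, we find
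\[
\det\Gamma'/\det\Gamma=|1-wu^*v|^2-(1+\tau)|w|^2\pi_x^2,\qquad w=\zeta/(1-\zeta S_{xx}).
\]
The left side is positive for all $|\zeta|\le1$, because $S'$ is then a contraction. So $1-wu^*v$ has no
zero in the disk, and $\E\log|1-wu^*v|=0$. On the circle, $|w^{-1}-u^*v|\le4$. Hence
$\E\log\det\Gamma'\le\log\det\Gamma-\theta^2/16$. But $-M^2\le\log\det\Gamma\le1$. So from any state the
expected number of further steps is at most $32M^{402}$. With probability at least $1-2^{-M}$ we finish
within $M^{404}$ steps.

By induction, each of these steps changes the entries of $S$ on the active set by at most $16KM^{-3000}$.
So the off-diagonal entries stay below $2M^{-1500}$, and $d_x\ge1/(2K)$. By \eqref{eq:M} and
\eqref{eq:holder}, $\cL_t\ge(1-M^{-90})\cF$. Suppose that $b$ is farther than $r$ from $D$ and from the
probes closed so far. Then \eqref{eq:step} bounds the entries of $S_{bD}$ by $(1+4K)^t\exp(-M^{500})$,
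so $\pi_b<\theta$. Thus all closed probes lie within $M^{404}r$ of $D$.

Now close $D$. By \eqref{eq:block}, $S'=S_{XX}+Z$, where $Z=S_{XD}Z_1$, $Z_1=\Theta(1-Y)^{-1}S_{DX}$, and
$Y=S_{DD}\Theta$. Clearly $\norm Z\le2$. Since $S_{DX}S_{DX}^*=1-YY^*$, we have
$\norm{Z_1}_{HS}^2=\Re\operatorname{tr}(2(1-Y)^{-1}-1)$. This is non-negative and pluriharmonic in the
polydisk, so its mean is at most $M$. With probability at least $1-M\tau$ we get
$\norm{\Gamma^{1/2}Z_1}^2\le5$, and hence $\sum_b|Z_{ab}|^2\le5\pi_a$. This gives the bound on $T_{ab}$.
For $\varphi$ vanishing on $D$,
\[
\cE_t(\varphi)\le\tfrac12\norm{[S_{XX},\varphi]}_{HS}^2+2\sum\pi_a\varphi_a^2,\qquad
\norm{[Z,\varphi]}_{HS}^2\le20\sum\pi_a\varphi_a^2 .
\]
Finally, $\sum\pi_a\varphi_a^2\le2(KM^{5/6}\theta^{1/6}+M^{-999})\cF_t(\varphi)\le M^{-30}\cF_t(\varphi)$.
\end{proof}

\section{The network at the first scale}\label{sec:first}

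In this section and the next, $\Omega$ is a box in $\Z^d$, $E\in I$, and $\lambda$ is small. Put
\[
\omega=\lambda^{10^{-6}/d},\qquad h=\lambda^{-1/(10d)},\qquad m_0=\lceil\lambda^{-2}\rceil .
\]
Run each motion in $\Omega$ until it leaves the strip $-\omega<\Im z<0$. The sites where it exits through
the lower side form a Bernoulli set $J$ of density $\lambda/\omega$. A point of $J$ is \emph{crowded} if
another point of $J$ lies within distance $h$. Close all crowded points farther than $5m_0$ from
$\Omega^c$. Denote by $P_0^\Omega$ both the remaining set of probes and the resulting state.

We compare $\cE$ with the lattice form
\[
\cS(\varphi)=\min\Big\{\omega\sum_{\text{edges }xy\text{ in }\Omega}(\psi_x-\psi_y)^2:\
\psi=\varphi\text{ at the probes}\Big\}.
\]
Let $\cO_{X,r}(\varphi)$ be the sum of $(\varphi_a-\varphi_b)^2$ over the pairs of probes in $X$ with
$|a-b|\le r$. Let $\partial_r\Omega$ be the set of sites of $\Omega$ within distance $r$ of $\Omega^c$.

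\begin{proposition}\label{prop:first}
There is $s_0\in(0,1)$ such that the following holds for every $q$, all $\lambda\le\lambda(q)$, and every
box with sides between $\lambda^{-2}$ and $\lambda^{-q}$. With probability at least $1-\lambda^q$, in the
state $P_0^\Omega$,
\begin{enumerate}[(i)]
\item $|G(x,y)|\le\lambda^q$ whenever $|x-y|\ge\lambda^{-2}$;
\item $T_{ab}\le1/h$ for distinct probes outside $\partial_{5m_0}\Omega$;
\item $\cE+\cO_{\partial_{6m_0}\Omega,\,m_0}\ge s_0\cS$.
\end{enumerate}
\end{proposition}
\begin{proof}
We discard without comment events of probability $O(\lambda^{q+1})$. In Steps 1--3 constants may depend
on $q$. Let $e(x)=(1+|x|)^{1-d}(1+\lambda|x|)^{-\nu}$, with $\nu$ large in terms of $q$. Then
\begin{equation}\label{eq:env}
\textstyle\sum_xe(x)\le C/\lambda,\qquad e(x-y)e(y-x')\le Ce(x-x')\big(e(x-y)+e(y-x')\big).
\end{equation}

\emph{Step 1: leaving the strip.} Let $G^0_\lambda$ be the free Green's function on $\Z^d$ at
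$E+i\lambda$. By Lemma \ref{lem:free} and the method of images, initially $|G(x,y)|^2\le Ce(x-y)$, and
$G(x,y)=G^0_\lambda(x-y)+O(\lambda^d)$ for $x\notin\partial_{m_0}\Omega$. Let $\tau_y$ be the exit time at
$y$. The explicit Laplace transform gives $\E e^{s\tau_y}\le1+Cs\lambda\omega$ for $0\le s\le\omega^{-2}$.
Hence $\sum_y\tau_ye(x-y)\le C\omega$ for all $x$.

The entry $G(x,x')$ is a continuous local martingale with differential $-G(x,y)G(y,x')\,dz_y$. Stop when
some entry has moved by $\omega^{1/3}e(x-x')^{1/2}$. Until then the quadratic variation is at most
$C\omega e(x-x')$, by \eqref{eq:env}. So stopping has probability at most
$C|\Omega|^2\exp(-c\omega^{-1/3})$, and we may assume it does not occur.

\emph{Step 2: clusters.} A union bound shows that every cube of side $h^5$ contains at most $C$ points of
$J$. A union bound over families of disjoint close pairs then shows that every cube of side $t$ contains
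at most $C(t^d\lambda^2\omega^{-2}h^d+\log^2\lambda)$ crowded points. So, for every $x$, the sum of
$e(x-y)$ over crowded $y$ with $|x-y|\ge h/3$ is at most $1/h$.

Split the points to be closed into \emph{groups}, the components for the relation $|y-y'|\le h$. Each
group has at most $C$ points. For each group choose $\rho=\omega^{-(10d)^{-i}}$, with $1\le i\le C$, such
that no distance within the group lies in $(\rho,\rho^{10d}]$. The group splits into \emph{clusters} of
diameter at most $\rho$, each farther than $\rho^{10d}$ from all other clusters. Write $\rho_\kappa$ for
the scale of a cluster $\kappa$. A site is \emph{far} from $\kappa$ if its distance to $\kappa$ is at
least $\rho_\kappa^{10d}/2$. Fix a point $y_\kappa$ in each cluster, and let $\beta_x$ be the sum of
$\rho_\kappa^{4d}e(x-y_\kappa)$ over the clusters from which $x$ is far. At most one group comes within
$h/3$ of $x$. If there is one, of scale $\rho$, then $\beta_x\le\omega+\rho^{-10d}$. Otherwise
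$\beta_x\le\omega$.

\emph{Step 3: closing the clusters.} Close the clusters in turn. Stop the motions if $\norm G$ reaches
$\lambda^{-q'}$. By Lemma \ref{lem:basic}(i) we can choose $q'=q'(q)$ so that this event may be
discarded. The entries of $G$ are now bounded martingales. We claim that, for $x,x'$ far from all clusters
closed so far, $G(x,x')$ has changed since Step 1 by at most
\begin{equation}\label{eq:boot}
C|\log\lambda|\,(\beta_x+\beta_{x'})^{1/2}e(x-x')^{1/2}.
\end{equation}
Suppose this holds before we close a cluster $\kappa$ of scale $\rho$. Let $G'$ be the resolvent at any
moment of the closing. It suffices to show, for $x,x'$ that are also far from $\kappa$,
\begin{equation}\label{eq:inc}
|(G'-G)(x,x')|^2\le C\rho^{4d}e(x-y_\kappa)e(x'-y_\kappa).
\end{equation}
Indeed, Azuma's inequality and \eqref{eq:env} then give \eqref{eq:boot}.

Let $B_j$ be the Euclidean ball of radius $20^jd\rho$ about $y_\kappa$, for $1\le j\le j_*$, where $j_*$ is
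a large constant. Let $Y_j$ be the set of endpoints of the edges leaving $B_j$. By Step 1,
\eqref{eq:boot}, and Lemma \ref{lem:free}(ii), on $B_{j_*}\cup Y_{j_*}$ the entries of $G$ are within
$\rho^{-5d/2}$ of those of $G^0_0$, the free Green's function at $E+i0$. Fix $y\in Y_{j_*}$ and put
\[
v=(G'-G)\delta_y,\qquad F^2=\sum_{a\notin\kappa}\eta_a|v_a|^2,\qquad M_j=\max_{Y_j}|v| .
\]
By \eqref{eq:ward}, $F^2\le2\Im G(y,y)+2\Im G'(y,y)\le C+2M_{j_*}$. We have $\cH v=0$ off $\kappa$. So
$f_j=\cH(1_{B_j^c}v)$ is supported in $Y_j$, with $\norm{f_j}_1\le C\rho^{d-1}M_j$, and
$\Im\ip{f_j,Gf_j}\le F^2$. On $Y_{j+1}$ we have $v=Gf_j$. Replacing $G$ by $G^0_0$ and using Lemma
\ref{lem:free}(iii), we obtain
\[
M_{j+1}\le CF+C\rho^{-5d/4}\norm{f_j}_1\le CF+M_j/\rho .
\]
Since $M_1\le2\lambda^{-q'}$, a large $j_*$ gives $M_{j_*}\le CF+1$. Therefore $M_{j_*}\le C$. In other
words, the entries of $G'-G$ on $Y_{j_*}$ are bounded.

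Let $u_x=\cH(1_{B_{j_*}}G\delta_x)$. It is supported in $Y_{j_*}$, and
$\norm{u_x}_1\le C\rho^de(x-y_\kappa)^{1/2}$. On $\kappa$ we have $Gu_x=G\delta_x$. Also $G'-G=GZG$ for a
matrix $Z$ supported on $\kappa$. Hence $(G'-G)(x,x')=u_x^T(G'-G)u_{x'}$, which proves \eqref{eq:inc}.

\emph{Step 4: conclusion.} We now have $|G(x,y)|^2\le Ce(x-y)$ for sites far from all clusters. Any other
site is the center of a cube of side at most $h^5$ whose outer boundary is far from all clusters. The
resolvents of these cubes have norm at most $\lambda^{-q'}$, by Lemma \ref{lem:basic}(i). The resolvent
identity gives (i), if $\nu$ is large.

Distinct probes $a,b$ outside $\partial_{5m_0}\Omega$ are far from all clusters and satisfy $|a-b|>h$.
This gives (ii). If also $|a-b|\le4/\lambda$, then $G(a,b)=(1+o(1))G_\lambda^0(a-b)$, so
$T_{ab}\ge c\omega^2\lambda^{d-1}$ by Lemma \ref{lem:free}(i). Partition $\Omega$ into boxes $Q$ with sides
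in $[1/\lambda,2/\lambda]$. By Chernoff's bound and Step 2, the number of probes in each is comparable to
$n_0=\lambda^{1-d}/\omega$. In the form on the left of (iii), any two probes in equal or adjacent boxes
are joined with weight at least $c\omega/n_0$. Let $\varphi_Q$ be the mean of $\varphi$ over the probes in
$Q$. The form then dominates
\[
c\omega\sum_Q\sum_{a\in Q}(\varphi_a-\varphi_Q)^2+c\omega n_0\sum_{Q\sim Q'}(\varphi_Q-\varphi_{Q'})^2 .
\]
Extending $\varphi$ by $\varphi_Q$ to the other sites of $Q$ proves (iii).
\end{proof}

\section{Multi-scale analysis of the network}\label{sec:msa}

Let $A=A(d)$ be a large integer, and put $r_j=m_j^{2A}$ and $m_{j+1}=r_j^{A^2}$. We group the indices
$j$ into rounds. Let $j_0=0$ and $\eps_0=1/h$. Given $j_k$ and $\eps_k$, put
\[
\ell_k=r_{j_k}^A,\qquad\eps_{k+1}=1/\ell_k,\qquad s_{k+1}=s_k-\eps_k^{1/400}.
\]
Within round $k$ we write $M=\ell_k^{d+2}$, $\alpha_{j_k}=\eps_k^{1/40}$, and
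$\alpha_{j+1}=\alpha_j^{21/20}$. Let $j_{k+1}-1$ be the first $j$ with $\alpha_j\le M^{-3000}$. Up to that
index, $\alpha_j\ge M^{-3150}$. The ratio $\log\ell_{k+1}/\log\ell_k$ is at most
$C(\log\ell_k/|\log\eps_k|)^C$. For small $\lambda$ it follows that $s_k\ge s_0/2$ and
\begin{equation}\label{eq:scales}
\ell_1\le\lambda^{-C},\qquad\log\ell_{k+3}\le|\log\eps_k|^C .
\end{equation}
For each $j$ partition the coordinate axes into intervals with lengths in $[m_j,2m_j)$. Their products
are the \emph{$j$-cells}. Our estimates do not depend on the choice of the partitions.

We define the states $P_j^\Omega$ and the good cubes together. A cube $Q$ of side $\ell_k$ is \emph{good}
if in the state $P_{j_k}^Q$ on $Q$, with $r=r_{j_k}$,
\begin{equation}\label{eq:good}
T_{ab}\le\eps_k\ \text{ for distinct probes outside }\partial_rQ,\qquad
\cE+\cO_{\partial_rQ,r}\ge s_k\cS .
\end{equation}
Otherwise it is \emph{bad}. Let $j_k<j\le j_{k+1}$. Only bad $\ell_k$-cubes contained in $\Omega$ are
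taken into account. In the middle third of every $j$-cell contained in $\Omega$, \emph{select} a point of
$P_{j-1}^\Omega$, if there is one. Prefer points farther than $m_j^{1/2}$ from all bad cubes, and break
ties lexicographically. The set $P_j^\Omega$ consists of those points of $P_{j-1}^\Omega$ that are
selected, or lie in $\partial_{5m_j}\Omega$, or, when $j<j_{k+1}$, lie within $3\ell_k$ of a bad cube. The
other points are closed.

Three properties follow by induction on $j$.
\begin{enumerate}[(a)]
\item Whether $x\in P_j^\Omega$ depends only on $\Omega\cap\Lambda_{6m_j}(x)$ and on the motions there.
\item If $Q\subset\Omega$ then $P_j^Q\supset P_j^\Omega\cap Q$, with equality outside $\partial_{5m_j}Q$.
\item A given $j$-cell in $\Omega$ misses $P_j^\Omega$ with probability at most $\exp(-m_j^{1/2})$.
\end{enumerate}
For (c), the case $j=0$ is clear, and the middle third of a $j$-cell contains $m_j^{1/2}$ cells of the
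previous level that behave independently, by (a). By (b), deciding whether $Q\subset\Omega$ is good
reveals nothing about the future of the probes $P_{j_k}^\Omega$. So the $P_j^\Omega$ are indeed states,
and all the sets $P_j^\Omega$ of round $k$ are known in the state $P_{j_k}^\Omega$.

Call $x$ \emph{$(r,\tau)$-screened} if $\norm{\cH u-\delta_x}_1\le\tau$ for some $u$ supported in
$\Lambda_r(x)$. Call $P_j^\Omega$ \emph{regular} if it meets every $j$-cell in $\Omega$, every site is
$(r_j,\exp(-r_j^{1/4}))$-screened, and $\norm G\le\exp(r_j^{1/5})$. In that case
\begin{equation}\label{eq:local}
\norm{G\delta_x-u}_2\le\exp(-r_j^{1/4}/2).
\end{equation}
So, up to this error, $G\delta_x$ is supported in $\Lambda_{r_j}(x)$ and determined by the state there.

\begin{theorem}\label{thm:msa}
If $\lambda$ is small, the following hold for all $j$ and $k$.
\begin{enumerate}
\item[$(A_j)$] In any box with sides at least $r_j$, in the state $P_j$, a given site fails to be
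$(r_j,\exp(-r_j^{1/4}))$-screened with probability at most $\exp(-r_j^{1/7})$.
\item[$(B_k)$] An $\ell_k$-cube is bad with probability at most $\ell_{k+1}^{-6d}$. For $k\ge1$ the
probability is at most $\exp(-\eps_{k-1}^{-c})$.
\end{enumerate}
\end{theorem}

We need two lemmas. The first is a standard multi-scale step (cf.\ \cite{vDK89}).

\begin{lemma}\label{lem:screen}
Let $R=m_j^A$. Suppose that in every box with sides in $[R,3R]$, in the state $P_j$, with probability at
least $1-R^{-3d}$ we have $|G(x,y)|\le R^{-d}$ for all $|x-y|\ge R/4$. Then $(A_j)$ holds.
\end{lemma}
\begin{proof}
Apply the hypothesis to $\Omega\cap\Lambda_R(y)$ and truncate $G\delta_y$ to $\Lambda_{R/2}(y)$. By (a),
$y$ is $(R,1/2)$-screened in $\Omega$ except with probability $R^{-3d}$. These events are independent at
distances above $5R$. Recall that $r_j=R^2$, and put $\Lambda=\Omega\cap\Lambda_{r_j}(x)$. Except with
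probability $2\exp(-R^{1/3})$, the set $\Lambda$ contains fewer than $R^{1/3}$ unscreened sites at mutual
distances above $5R$, and the inverse $\tilde G$ of $\cH|_\Lambda$ has norm at most $\exp(R^{2/5})$.

There is then $t\in[r_j/4,r_j/2]$ such that all $y$ with $||y-x|-t|\le2R^{8/5}$ are $(R,1/2)$-screened.
By iteration, the sites with $||y-x|-t|\le1$ are $(R^{8/5},\exp(-cR^{3/5}))$-screened. At these sites
$|\tilde G(x,y)|\le\exp(R^{2/5}-cR^{3/5})$. Take $u=1_{\Lambda_t(x)}\tilde G\delta_x$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $\Omega$ have sides at least $\ell_k$, with $\log|\Omega|\le m_{j_k}$. Suppose that $P_{j_k}^\Omega$ is
regular, and that so is $P_{j_k}^Q$ for every $\ell_k$-cube $Q\subset\Omega$. Let $F$ be the set of sites
within $3\ell_k$ of $\Omega^c$ or of a bad cube. Then in the state $P_{j_k}^\Omega$ we have
$T_{ab}\le2\eps_k$ for distinct probes off $F$, and
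\[
\cE+\cO_{F,r_{j_k}}\ge(s_k-\ell_k^{-1/2})\cS .
\]
\end{lemma}
\begin{proof}
Write $m=m_{j_k}$, $r=r_{j_k}$, $\ell=\ell_k$. In this proof the exponents $C$ do not depend on $A$. Errors
of size $\exp(-r^{1/5})$ in the coefficients of a network are negligible, because
$(\varphi_a-\varphi_b)^2\le|\Omega|\cS(\varphi)/\omega$. By \eqref{eq:local}, the networks of $\Omega$ and
of each $Q$ have range $r$ and agree outside $\partial_{3r}Q$, up to negligible errors. This gives the
first claim.

The same locality holds for $\cS$. Indeed, $\cS(\varphi)=\sum\sigma_{ab}(\varphi_a-\varphi_b)^2$, where
$\sigma_{ab}\le1$ is the rate at which the lattice walk with jump rates $\omega$ leaves $a$ and next meets
the probes at $b$. Every site is within $4m$ of a probe, so the walk killed at the probes has spectral gap
at least $m^{-C}$. It survives for time $r^{1/2}$, or makes $r$ jumps in that time, with negligible
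probability.

Let $\psi$ be the minimizer in $\cS(\varphi)$, and apply \eqref{eq:good} to $\psi$ in every good $Q$. The
terms of the left side with an endpoint in $\partial_{3r}Q$ add up to at most $r^C$ times the energy of
$\psi$ in $\partial_{5r}Q$. On the right side drop such terms. Sum over $Q$ and divide by $\ell^d$. A site
lies in $\partial_{5r}Q$ for at most $Cr\ell^{d-1}$ cubes, and a pair lies in at most $\ell^d$ cubes. A
pair with $|a-b|\le r$ and $a\notin F$ lies in $Q\setminus\partial_{3r}Q$ for at least $(1-Cr/\ell)\ell^d$
good cubes. We get $\cE+r^C\ell^{-1}\cS\ge s_k\cS-\cO_{F,r}$, and $\ell=r^A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:msa}]
Proposition \ref{prop:first}, Lemma \ref{lem:screen}, and \eqref{eq:scales} give $(A_0)$ and $(B_0)$.
Assume $(B_k)$, and $(A_j)$ for $j\le j_k$. We prove $(A_{j^*})$ for $j^*=j_k+1,\dots,j_{k+1}$ in turn,
and then $(B_{k+1})$.

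Call an event \emph{likely} if it fails with probability at most $\exp(-\eps_k^{-c})$. By
\eqref{eq:scales} we may intersect $\ell_{k+1}^C$ likely events. By (c) and Lemma \ref{lem:basic}(i),
regularity is likely at every level $j\ge j_k$ for which $(A_j)$ is known. We take $K=C/\omega$ with $C$
large. Then $K$ and $\log\ell_{k+1}^d$ are much smaller than $\alpha_j^{-1/1000}$.

\emph{Step 1: thinning.} We treat two cases together.
\begin{enumerate}[(I)]
\item $\Omega$ has sides in $[R,3R]$, where $R=m_{j^*}^A$, and contains no bad $\ell_k$-cube.
\item $\Omega$ is an $\ell_{k+1}$-cube with at most $\ell_k$ disjoint bad $\ell_k$-cubes, and
$j^*=j_{k+1}$.
\end{enumerate}
Let $U=P_{j^*}\cap\partial_{5m_{j^*}}\Omega$. Let $D$ be the set of points of $P_{j_k}\setminus U$ within
$3\ell_k$ of a bad cube, and let $N_j=P_j\setminus(U\cup D)$. Then $|D|\le M$, and $|U|\ge|\Omega|^{1/2}$ by
regularity. For $j>j_k$ the points of $N_j$ are selected points, so they are at least $m_j/2$ apart.

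In case (I) let $\cV$ consist of the functions vanishing on $U$, and let $\cP=0$. In case (II) let $\cV$
consist of the functions that vanish on $D$ and have sum zero on $U$, and let $\cP=\cO_{U,r_{j^*}}$. Let
$\varphi\in\cV$, let $\psi$ be the minimizer in $\cS(\varphi)$, and let $\bar\psi$ be its mean. The
Sobolev--Poincar\'e inequality for $d\ge3$ gives $\norm{\psi-\bar\psi}_6^2\le C\cS(\varphi)/\omega$.
Also $|\bar\psi|\le|U|^{-1/6}\norm{\psi-\bar\psi}_6$. Hence
\begin{equation}\label{eq:sob}
\norm\varphi_{12}^2\le C\cS(\varphi)/\omega .
\end{equation}
In case (II) every point of $U$ has at least $r^{1/2}$ points of $U$ within distance $r=r_{j^*}$. So
\begin{equation}\label{eq:U}
\max_U\varphi^2\le2r^{-1/2}\cP+2r^{-1/12}\norm\varphi_{12}^2\le M^{-1200}(\cP+\cS).
\end{equation}
The probes in $F$ belong to $U\cup D$, so $\cO_{F,r_{j_k}}\le\cP+M^2\max_U\varphi^2$. By Lemma
\ref{lem:glue}, $\cF\ge(s_k-2\ell_k^{-1/2})\cS$ in the state $P_{j_k}$.

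We claim that for $j_k\le j<j^*$ it is likely that, in the state $P_j$, the set $N_j$ is $\alpha_j$-flat
and
\begin{equation}\label{eq:Fj}
\cF\ge\Big(s_k-2\ell_k^{-1/2}-\sum_{j_k\le i<j}\alpha_i^{1/8}\Big)\cS .
\end{equation}
Note that \eqref{eq:sob}--\eqref{eq:Fj} give $\norm\varphi_{12}^2\le K\cF$ and
$\max_U\varphi^2\le M^{-1100}\cF$. By \eqref{eq:holder}, condition \eqref{eq:jump} then holds for every
active probe as long as \eqref{eq:keep} holds.

For $j=j_k$, flatness follows from \eqref{eq:TX} and Lemma \ref{lem:green}(i). To pass from $j$ to $j+1$,
close $N_j\setminus N_{j+1}$ in uniformly random order and apply Proposition \ref{prop:thin}. This gives
\eqref{eq:Fj}. In the state $P_j$ the entries of $S$ between distinct points of $N_{j+1}$ are negligible,
by \eqref{eq:local}. So \eqref{eq:new} gives $\norm{\mu^a}_2\le3\alpha_j^{1.08}\le\alpha_{j+1}$. For
$X\subset N_{j+1}$, the off-diagonal parts of the new and the old $T^X$ differ in norm by at most
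$4\alpha_j^{1/8}\le\alpha_{j+1}^{1/10}$. By \eqref{eq:TX} and Lemma \ref{lem:green}(ii), the old entries
are at most $CK^2(r_j/m_{j+1})^{1/11}\le\alpha_{j+1}^3$. This proves the claim.

\emph{Step 2: screening.} We check the hypothesis of Lemma \ref{lem:screen} for $j^*$. By $(B_k)$ we are
in case (I), except with probability $R^{-4d}$. Write $j=j^*-1$, $m=m_{j^*}$, $\alpha=\alpha_j$,
$B=N_j\setminus N_{j^*}$, and $n=|\Omega|$. Start from a regular state $P_j$ as in Step 1, with
$\norm G\le R^{14d}$. The last bound fails with probability at most $R^{-4d}$.

It is likely that every site is within $4m$ of $P_{j^*}$. Then \eqref{eq:Fj} gives $1-T_{BB}\ge m^{-C}$.
Since $\log n\le m$, the row sums of $g_B$ are at most $m^{C_1}$, with $C_1=C_1(d)$. Its off-diagonal
entries are at most $\alpha^{1/13}$, by Lemma \ref{lem:green}(i).

The final state does not depend on the order of closing, so we may choose the order. First close $B$ in
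uniformly random order, until the remaining set $B'$ has $\lfloor m^{-C_1-1}|B|\rfloor$ points. By
Chernoff's bound for sampling without replacement, it is likely that
$\sum_{y\in B'\setminus\{x\}}g_B(x,y)\le\alpha^{1/20}$ for all $x$. From then on choose $x$ uniformly from
the half of $B_t$ on which $\beta_x=\sum_{y\in B_t\setminus\{x\}}T_{xy}$ is smallest. Proposition
\ref{prop:thin} applies to this order. We stop if its bounds or the bound for $B'$ fail. In the second
phase, \eqref{eq:TX} and \eqref{eq:keep} show that the mean of $\beta_x$ over $B_t$ is at most
$\alpha^{1/20}+4\alpha^{1/8}$. So the chosen probe has $\beta_x\le4\alpha^{1/20}$.

Let $p=p(d)$ be large, and put $\Xi_t=\sum_{a,b\in B_t}T_{ab}|a-b|^p$. Closing $x$ raises $\Xi_t$ on
average by at most $2^p(\beta_x/d_x)\sum_{b\in B_t}T_{xb}|x-b|^p$. In the first phase use $\beta_x\le d_x$.
In the second use $\beta_x/d_x\le8K\alpha^{1/20}\le2^{-p}/\log n$. If $A$ is large in terms of $p$, we get
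\[
\E\,\Xi_t\le Cm^{(C_1+1)2^p}nr_j^p\le R^{d+1}.
\]
So, at a cost of $R^{-4d}$ in probability, we may also stop when $\Xi_t$ exceeds $R^{6d+2}$.

For $y\in\Omega$ put $Y_t^y=\sum_{b\in B_t}|G(y,b)|^2(1+|y-b|)^p$. By \eqref{eq:step}, closing $x$ raises
$|G(y,b)|^2$ on average by $|G(y,x)|^2T_{xb}/d_x$. In particular $\sum_{b\in B_t}|G(y,b)|^2$ is a
supermartingale. We also have
\[
(1+|y-b|)^p\le(1+1/\log n)(1+|y-x|)^p+(C\log n)^p|x-b|^p .
\]
Hence $\E Y_t^y\le R^{C_2}$, with $C_2=C_2(d)$ independent of $p$. If $|y-y'|\ge R/4$, a single step changes
$G(y,y')$ by at most $CK(Y_t^yY_t^{y'})^{1/2}(R/8)^{-p/2}$. Initially $G(y,y')$ is negligible, by
\eqref{eq:local}. For $p$ large, Markov's inequality gives the hypothesis of Lemma \ref{lem:screen}. This
proves $(A_{j^*})$.

\emph{Step 3: good cubes.} Disjoint cubes are bad independently, so by $(B_k)$ case (II) is likely. Step 1
takes us to the state $P_j$ with $j=j_{k+1}-1$. There $\alpha_j\le M^{-3000}$, and Lemma \ref{lem:heal}
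applies with $r=r_j$. The bad cubes are covered by $\ell_k$ cubes of side $3\ell_k$, and $P_j$ meets every
$j$-cell. So all points of $N_{j+1}$ are farther than $m_{j+1}^{1/2}$ from the bad cubes, and the lemma
closes none of them. Afterwards the active set is $M^{-199/40}$-flat, by Lemma \ref{lem:green}(i). Close the
active probes outside $N_{j+1}$, using Proposition \ref{prop:thin}. We arrive at the state $P_{j_{k+1}}$,
with $T_{ab}\le M^{-4}\le\eps_{k+1}$ for distinct probes off $U$, and $\cE+\cP\ge s_{k+1}\cS$ on functions
with sum zero on $U$. Adding a constant removes the last restriction. So it is likely that $\Omega$ is
good. By \eqref{eq:scales} this proves $(B_{k+1})$.
\end{proof}

\section{Conduction implies slow decay}\label{sec:bar}

We return to the bar. From now on $\lambda$ is fixed and constants may depend on it. By Lemma
\ref{lem:basic}(iv) we may assume that $L$ is large. Choose $k$ with $\ell_{k+1}\le L<\ell_{k+2}$, and put
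$r=r_{j_k}\le L^{1/A}$. By \eqref{eq:scales}, $\log L\le|\log\eps_{k-1}|^C$.

Let $\Omega\subset\Lambda$ be a segment of length at most $2L^{10d}$. Partition $\Z$ and $\Z/L\Z$ into
intervals to form the cells, and define $P_{j_k}^\Omega$ by the rules of sections \ref{sec:first} and
\ref{sec:msa}. We regard it as a state on $\Lambda$, with the motions outside $\Omega$ not yet started. A
\emph{window} is a segment $\{|x_1-t|\le W\}$ at distance at least $W$ from $\Omega^c$. Its \emph{tent} is
the function $\chi=(1-|x_1-t|/W)_+$.

\begin{lemma}\label{lem:clean}
For every $q$, the following hold with probability $1-O(L^{-q})$. Every site of $\Omega$ is within $r$ of
a probe. In every window,
\begin{enumerate}[(i)]
\item $T_{ab}\le2\eps_k$ for $a\ne b$, and $\sum_{b:|b-a|>r}T_{ab}\le L^{-q}$;
\item $\cE(\varphi)\ge c\,\cS(\varphi)$ for $\varphi$ supported in the window;
\item $\cE(\chi)\le C$.
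\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{thm:msa} we may assume that all $\ell_k$-cubes in $\Omega$ are good and have regular
states. Since $\eta=\lambda$ off $\Omega$, we have $\norm G\le C(1+\norm{1_\Omega G1_\Omega})$. So we may
also assume $\norm G\le\exp(r^{1/5})$. Then \eqref{eq:local} holds away from the ends of $\Omega$. This is
all that the proof of Lemma \ref{lem:glue} uses about $G$, so (i) and (ii) follow.

For (iii), replace $T_{ab}$ by $0$ if $|a-b|>r$, and otherwise by its value for the restriction of the
state to $\Lambda_{2r}(a)$. By screening and Lemma \ref{lem:basic}(i), this changes $\cE(\chi)$ by $o(1)$,
except with probability $O(L^{-q})$. The result is a sum over $a$ of $O(W^2)$ terms of size at most
$r^2/W^2$, with range of dependence $O(r)$. Its mean is bounded, by Lemma \ref{lem:super}. By Hoeffding's
inequality it exceeds its mean by $1$ with probability at most $\exp(-L)$.
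\end{proof}

\begin{proposition}\label{prop:link}
There are $\theta,C>0$ such that, conditionally on a state as in Lemma \ref{lem:clean},
\[
\E\log|G_\Lambda^E(a,b)|\ge-C
\]
for any two distinct probes $a,b$ within longitudinal distance $\theta W$ of the center of a window.
\end{proposition}
\begin{proof}
Let the active set $N$ consist of the probes in the window. Let $\cV$ be the functions supported in $N$,
and $\cP=0$. Cut $\Omega$ into segments with lengths in $[L,2L]$. For $\varphi\in\cV$ let $\psi$ be the
minimizer in $\cS(\varphi)$. Write $\psi=\bar\psi+\psi^\perp$, where $\bar\psi$ is the mean of $\psi$ on each
of these segments. The Sobolev--Poincar\'e inequality and Lemma \ref{lem:clean}(ii) give
\begin{equation}\label{eq:split}
\norm{\psi^\perp}_6^2\le C\cE(\varphi),\qquad
|\bar\psi_x-\bar\psi_y|^2\le C\,\frac{|x_1-y_1|+L}{W}\,\cE(\varphi).
\end{equation}
Since $\psi$ vanishes at the probes next to the window, $\max\varphi^2\le C\cE(\varphi)$. So the entries of
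$g=g_N$ are bounded.

\emph{Step 1: $g(a,b)\ge c$.} Let $\nu_a=\mu^a/d_a$. Up to a negligible error it is a probability vector
on $\Lambda_r(a)$, and its entries are $o(1)$ as $L\to\infty$. Thus $\ip{\nu_a,\chi}\ge1/2$, and Lemma
\ref{lem:clean}(iii) gives $\ip{\nu_a,g\nu_a}\ge c_1>0$. The same holds for $b$. By \eqref{eq:split},
$\ip{\nu_a-\nu_b,g(\nu_a-\nu_b)}\le C\theta+o(1)$. For small $\theta$ we conclude that
$g(a,b)\ge\ip{\nu_a,g\nu_b}\ge c_1/2$.

\emph{Step 2: closing all but boundedly many probes.} Let $\kappa_0=2\eps_k$ and
$\kappa_{i+1}=3\kappa_i^{1/40}$. We perform one stage for each $i$ with $\kappa_i\le\kappa_*$, where
$\kappa_*$ is a small constant. Choose decreasing sets $N_i'\subset N$ as follows. Take a dyadic grid of
longitudinal coordinates in the window, with mesh comparable to $\kappa_iW$. Let $N_i'$ consist of $a$,
$b$, and one probe within longitudinal distance $L$ of each grid point. This is possible because
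$\kappa_0W\gg L$, and $|N_i'|\le C/\kappa_i$.

At the start of stage $i$ we assume that $T_{xy}\le\kappa_i$ for distinct active probes, and that $\cE$ is
within a factor $2$ of the reduction of the initial form. Write $\kappa=\kappa_i$ and
$\alpha=\kappa^{1/40}$. Suppose that $\varphi$ vanishes at all but two points of $N_i'$. Every part of the
window of length $\kappa^{1/2}W$ contains at least $c\kappa^{-1/2}$ zeros of $\psi$. At one of them
$|\psi^\perp|^2\le C\kappa^{1/6}\cE(\varphi)$. By \eqref{eq:split},
$\bar\psi^2\le C\kappa^{1/6}\cE(\varphi)$ in the whole window. So, for a large constant $K$ and all
subprobability vectors $\mu$,
\begin{equation}\label{eq:wire}
\textstyle\sum\mu_x\varphi_x^2\le K(\norm\mu_2^{1/3}+\kappa^{1/6})\cE(\varphi).
\end{equation}
Let $B$ be the set of active probes outside $N_i'$. By \eqref{eq:TX} and Lemma \ref{lem:green}(i), the
active set is $\alpha$-flat for $B$.

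We close probes of $B$ as long as $|B_t|\ge\kappa^{-2}$. To apply Proposition \ref{prop:thin} we must
check \eqref{eq:jump}. Let $\cF$ be the form at the start of the stage. Decompose
$\varphi=\varphi_0+\varphi_1$, where $\varphi_0$ vanishes on $N_i'$ and $\varphi_1$ is $\cF$-orthogonal to
all such functions. By \eqref{eq:wire} and \eqref{eq:keep}, $\var_x(\varphi_0)\le3K\alpha^{1/3}\cF(\varphi)$.
The functions $\varphi_1$ form a space of dimension $|N_i'|$. Since $\sum_x\var_x\le4\cF$, the traces of
the forms $\var_x$ on this space add up to at most $4|N_i'|$. So for at least half of the $x\in B_t$ we
have $\var_x(\varphi_1)\le C\kappa\cF(\varphi)$ for all $\varphi$. These $x$ satisfy \eqref{eq:jump}, and we
choose uniformly among them.

Stage $i$ fails with probability at most $\exp(-\kappa_i^{-c})$. In that case we stop the whole procedure
at the moment of failure. Otherwise it leaves at most $C\kappa_i^{-2}$ active probes, with
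$T_{xy}\le3\alpha=\kappa_{i+1}$.

\emph{Step 3: the cost.} Let $n$ be the number of active probes when the procedure ends. If all stages
succeed, $n$ is bounded in terms of $\kappa_*$. If stage $i\ge1$ fails then $n\le\kappa_i^{-C}$, and if
stage $0$ fails then $n\le3W^2$. Since $\log W\le|\log\kappa_0|^C$, we get $\E\,n^2\le C$.

In all cases the final form is within a factor $1\pm C\kappa_*^{1/320}$ of the reduction of the initial
one. If $\kappa_*$ is small, the final matrix $g$ has bounded entries and $g(a,b)\ge c_1/4$. Let $X$ be any
set of active probes with $a\in X$ and $b\notin X$. Then
\[
g(a,b)=\sum_{x\in X,\ y\notin X\text{ active}}g_X(a,x)T_{xy}g(y,b),
\]
so some $T_{xy}$ in this sum is at least $c/n^2$. Therefore $a$ and $b$ are joined by a path of at most $n$
active probes, with $|G(x,y)|\ge c/n$ on each link. Condition on the final state of the procedure. Apply
Lemma \ref{lem:basic}(iii) along the path and Lemma \ref{lem:basic}(ii) to each link. This gives
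$\E\log|G_\Lambda^E(a,b)|\ge-Cn\log n$. It remains to average over that state.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:green} and \ref{thm:main}]
First let $y_1-x_1=L^{10d}$, and suppose that $\Lambda$ contains
$\Omega=[x_1-4W,y_1+4W]\times\mathbb T$. On the event of Lemma \ref{lem:clean}, choose distinct probes
$a_0,\dots,a_m$ with longitudinal gaps at most $\theta W$, such that $|a_0-x|\le L$, $|a_m-y|\le L$, and
$m\le CL^{10d}/W$. By Lemma \ref{lem:basic}(iii) and Proposition \ref{prop:link}, conditionally on the
state,
\[
\E\log|G_\Lambda^E(x,y)|\ge\E\log|G_\Lambda^E(x,a_0)|+\E\log|G_\Lambda^E(a_m,y)|-Cm .
\]
Sum Lemma \ref{lem:basic}(iv) over the possible positions of $a_0$ and $a_m$. This shows that the first two
terms contribute $O(L^{3d})$ to the full expectation. By the same lemma and Cauchy--Schwarz, the
complementary event contributes $O(1)$. Hence $\E\log|G_\Lambda^E(x,y)|\ge-CL^{10d}/W$.

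For general $x,y$, divide the interval between them into such pieces and two end pieces of length at most
$2L^{10d}$. Apply Lemma \ref{lem:basic}(iii) in the initial state, where every site is a probe. Bound the
end pieces by Lemma \ref{lem:basic}(iv). This proves Theorem \ref{thm:green}. Theorem \ref{thm:main}
follows from \eqref{eq:gamma} and Proposition \ref{prop:easy}.
\end{proof}

\appendix

\section{The free Green's function}

Let $\epsilon(k)=-2\sum\cos k_i$, and let $G^0_\lambda$ be the kernel with symbol
$(\epsilon(k)-E-i\lambda)^{-1}$.

\begin{lemma}\label{lem:free}
The following hold uniformly for $E\in I$ and $0<\lambda\le1$, for every $\nu$.
\begin{enumerate}[(i)]
\item $|G^0_\lambda(x)|^2\le C_\nu(1+|x|)^{1-d}(1+\lambda|x|)^{-\nu}$. If $C\le|x|\le4/\lambda$ then
$|G^0_\lambda(x)|^2\ge c|x|^{1-d}$.
\item $|G^0_\lambda(x)-G^0_0(x)|\le C\lambda(1+|x|)^2$.
\item If $f$ is supported in $\{|x|_2\le|y|_2/10\}$ then
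$|(G^0_0f)(y)|\le C(\Im\ip{f,G^0_0f})^{1/2}+C_\nu|y|^{-\nu}\norm f_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\phi\in C_c^\infty(-2d,-2d+2)$ equal to $1$ near $I$. The part of the symbol carrying the factor
$1-\phi(\epsilon)$ is smooth in $(k,\lambda)$, so its kernel decays rapidly. The rest is
\[
i\int_0^\infty e^{-\lambda t}\int\phi(\epsilon(k))\,e^{ik\cdot x-it(\epsilon(k)-E)}\frac{dk}{(2\pi)^d}\,dt .
\]
On the support, $\nabla\epsilon\ne0$ and the Hessian of $\epsilon$ is positive definite. The inner integral
decays rapidly in $t+|x|$ unless $t\asymp|x|$. This gives (ii). Put $t=s|x|_2$. By strict convexity the
phase has exactly one critical point in $(k,s)$, and it is non-degenerate. The $s$-derivatives of
$e^{-\lambda t}$ are $O(e^{-c\lambda|x|})$. Stationary phase in $d+1$ variables gives (i).

For (iii), replace $x$ by $y-x$. Insert a smooth cutoff $a(k)$ that equals $1$ where the angle between
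$\nabla\epsilon$ and $y$ is at most $\pi/3$, and $0$ where it is at least $\pi/2$. By non-stationary
phase, $1-a$ contributes $O(|y|^{-\nu})$. So does $a$, when integrated over $t<0$. Up to such errors,
$(G^0_0f)(y)$ is therefore a constant times $\int\delta(\epsilon(k)-E)a(k)\hat f(k)e^{ik\cdot y}dk$. Since
$\Im\ip{f,G^0_0f}=c\int\delta(\epsilon(k)-E)|\hat f(k)|^2dk$, Cauchy--Schwarz finishes the proof.
\end{proof}

\section{Martingale inequalities}

\begin{lemma}\label{lem:mart}
Let $X_t$ be a martingale with $X_0=0$ and increments $\xi_t$.
\begin{enumerate}[(i)]
\item Suppose that the $\xi_t$ are $n_1\times n_2$ matrices of norm at most $b$, and that the sums of the
conditional means of $\xi_t\xi_t^*$ and of $\xi_t^*\xi_t$ have norm at most $v$. Then
\[
\mathbb P\big(\max_t\norm{X_t}\ge s\big)\le(n_1+n_2)\exp\Big(-\frac{s^2}{2v+2bs/3}\Big).
\]
\item Suppose that the $\xi_t$ are complex numbers with $|\xi_t|\le b_t$, where the $b_t$ are predictable
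and $\sum b_t^2\le v$. Then for $s,v_0>0$ the probability that $|X_t|^2>s(v_0+\sum_{u\le t}b_u^2)$ for some
$t$ is at most $C\log(2+v/v_0)e^{-cs}$.
\end{enumerate}
\end{lemma}

Part (i) is Tropp's matrix Freedman inequality \cite{Tro11}. Part (ii) is Azuma's inequality, applied on
each dyadic range of $v_0+\sum_{u\le t}b_u^2$.

\end{document}
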